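\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cU{\mathcal{U}}
\def\epsilon{\varepsilon}
\newcommand{\me}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Traveling waves and propagating terraces for time almost periodic and time ergodic multistable reaction-diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $u_t=u_{xx}+f(t,u)$ between two stable states $0$ and $1$, with no hypothesis on the dynamics in between. For almost periodic $f$, we prove that an almost periodic traveling wave exists if and only if a strict inequality between two invasion speeds holds, and also if and only if a merely measurable wave exists. For every stationary ergodic $f$, we construct a terrace of measurable waves with deterministic ordered speeds. Almost surely it attracts all front-like solutions, along sets of times of density arbitrarily close to one and away from a possible degenerate layer of speed zero. In particular, spreading speeds exist almost surely. Finally, we construct a smooth almost periodic equation for which the spreading speed does not exist, so the exceptional null set cannot be removed.
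\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

We consider solutions $0\le u\le 1$ of
\begin{equation}\label{main}
u_t=u_{xx}+f(t,u),\qquad x\in\R,
\end{equation}
where $f:\R\times[0,1]\to\R$ is continuous, and of class $C^1$ in $u$. The following two assumptions will be used.
\begin{itemize}
\item[(A1)] $f$ is almost periodic in $t$, uniformly in $u\in[0,1]$.
\item[(A2)] $f(t,0)=f(t,1)=0$, and there are $K\geq1$, $\gamma>0$, $\delta_0\in(0,1/4)$ such that $|f_u|\le K$, $f_u$ is $K$-Lipschitz in $u$, and $f_u\le-\gamma$ for $u\in[0,\delta_0]\cup[1-\delta_0,1]$.
\end{itemize}
Following Shen \cite{s99}, an \emph{almost periodic traveling wave} is an entire solution $U(t,x-X(t))$ such that $U(t,-\infty)=1$ and $U(t,+\infty)=0$ uniformly in $t$, the profile $U$ is almost periodic in $t$ locally uniformly in $x$, and $X'$ is almost periodic. Ding \cite{ding} determined the average speed of such waves in the limits of fast and slow oscillations. Their existence is a hypothesis in that paper, which points to the complexity of the ODE $z'=f(t,z)$ as the obstacle to proving it. This leaves two basic questions. When does the wave exist? How do solutions propagate when it does not?

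For autonomous equations, the answers go back to Fife and McLeod \cite{fm}. Two stacked waves merge into one exactly when the upper wave is the faster. Otherwise solutions split into waves with ordered speeds, forming what is now called a propagating terrace \cite{dgm}. Pol\'a\v cik \cite{po} completed the autonomous theory. Terraces for periodic equations were studied in \cite{dgm,gr,dm,ww}. The work closest to ours is that of Ding and Matano \cite{dm} on time periodic equations, which assumes that $[0,1]$ can be decomposed into finitely many periodic waves.

Beyond the periodic case, the results known to us give sufficient conditions for a single wave. Extending \cite{abc}, Shen \cite{s99,s06} proved existence when the ODE is bistable, with a unique and unstable solution separating $0$ from $1$. In \cite{s04,s06} she showed that a generalized or random wave exists provided that a wave-like solution does. Zlato\v s \cite{z} proved existence under a quantitative condition on $f$, and showed that it can fail even if $f$ is periodic and each $f(t,\cdot)$ is bistable.

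We answer the first question under (A1)--(A2) alone, and the second in the more general ergodic setting. Write $g\cdot s=g(\cdot+s,\cdot)$.
\begin{itemize}
\item[(E)] $\Omega$ is a translation invariant set of functions satisfying (A2) with common constants, it is compact for locally uniform convergence, and $\nu$ is an ergodic invariant probability measure on $\Omega$.
\end{itemize}
This covers stationary ergodic random nonlinearities with uniform bounds and a uniform modulus of continuity. Under (A1)--(A2) we always take for $\Omega$ the hull of $f$, and for $\nu$ its unique invariant probability measure. We study the family of equations
\begin{equation}\label{eqg}
u_t=u_{xx}+g(t,u),\qquad g\in\Omega .
\end{equation}
The ODE need not have any almost periodic solution strictly between $0$ and $1$, so we work with measurable objects.

\begin{defi}\label{def}
{\rm (i)} A \emph{state} is a measurable map $a:\Omega\to[0,1]$ such that $t\mapsto a(g\cdot t)$ solves $z'=g(t,z)$ for a.e.\ $g$. Its \emph{exponent} is $\lambda(a)=\int_\Omega g_u(0,a(g))\,d\nu$. States other than $0$ and $1$ are called \emph{intermediate}.

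{\rm (ii)} The \emph{visits} to a set $G\subset\Omega$ are the times $t$ with $g\cdot t\in G$. A function of $(t,g)$ converges \emph{essentially} if, for every $\epsilon>0$, there is a compact $G$ with $\nu(G)>1-\epsilon$ such that, for a.e.\ $g$, it converges as $t\to+\infty$ along the visits to $G$.

{\rm (iii)} A \emph{measurable wave} connecting two states $a<b$ is a measurable function $U(g,x)$ such that, for a.e.\ $g$, the profile $U(g,\cdot)$ decreases from $b(g)$ to $a(g)$, $U(g,0)=(a(g)+b(g))/2$, and $U(g\cdot t,x-X(t,g))$ is an entire solution of \eqref{eqg} for some $X$ with $X(0,g)=0$. It has \emph{average speed} $c\in\R$ if $X(t,g)/t\to c$ essentially.
\end{defi}

By ergodicity, any two states are ordered a.e., and the visits to $G$ have density $\nu(G)$. Essential convergence implies convergence in measure.

Let $[0,\theta_-(g))$ and $(\theta_+(g),1]$ be the sets of values $z(0)$ for which the solution of $z'=g(t,z)$ tends to $0$ and to $1$, respectively. By (A2), $\delta_0<\theta_-\le\theta_+<1-\delta_0$, the functions $\theta_-$ and $-\theta_+$ are lower semicontinuous, and $\theta_\pm(g\cdot t)$ solve the ODE for every $g$. By Poincar\'e recurrence, all intermediate states lie between $\theta_-$ and $\theta_+$. A solution of \eqref{eqg} is called \emph{front-like} if
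$$\liminf_{x\to-\infty}u(0,x)>\theta_+(g),\qquad \limsup_{x\to+\infty}u(0,x)<\theta_-(g).$$
No monotonicity is required. For $0<\alpha<\delta_0$, we locate the rear and leading edges of a function $w$ by
$$\ell_\alpha(w)=\inf\{x: w(x)\le1-\alpha\},\qquad r_\alpha(w)=\sup\{x:w(x)\ge\alpha\}.$$

\subsection{Existence of almost periodic traveling waves}

For an intermediate state $a$, let $H_a^+$ and $H_a^-$ solve \eqref{eqg} with initial data $\one_{x<0}+a(g)\one_{x\ge0}$ and $a(g)\one_{x<0}$. The speed at which $1$ invades $a$, and the speed at which $a$ invades $0$, are
\begin{equation}\label{cpm}
c^+(a)=\lim_{t\to+\infty}\frac1t\int_\Omega\ell_\alpha(H_a^+(t))\,d\nu,\qquad
c^-(a)=\lim_{t\to+\infty}\frac1t\int_\Omega r_\alpha(H_a^-(t))\,d\nu .
\end{equation}
These limits exist and do not depend on $\alpha$ (Lemma \ref{inv}).

\begin{theo}\label{thA}
Let {\rm (A1)--(A2)} hold. The following statements are equivalent.
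\begin{itemize}
\item[\rm(a)] Equation \eqref{main} has an almost periodic traveling wave.
\item[\rm(b)] For some solution $u$ of \eqref{main} and some $M>0$, the set of times $t>0$ at which $\{u(t,\cdot)\le\delta_0\}$ and $\{u(t,\cdot)\ge1-\delta_0\}$ are at distance at most $M$ has positive upper density.
\item[\rm(c)] There is a measurable wave connecting $0$ and $1$.
\item[\rm(d)] $c^+(a)>c^-(a)$ for every intermediate state $a$ with $\lambda(a)\le0$.
\item[\rm(e)] $c^+(\theta_-)>c^-(\theta_+)$.
\end{itemize}
\end{theo}

Statement (d) is the almost periodic form of the Fife--McLeod criterion. It is also related to the counter-propagation hypothesis of Fang and Zhao \cite{fz}, which is a sufficient condition for bistable autonomous or periodic semiflows. It holds trivially when all intermediate states have positive exponents. By (e), one inequality decides the question, however many states there are. The implication (c)$\Rightarrow$(a) is a rigidity property that the ODE does not share, since states may be discontinuous on the hull. By (b), if there is no almost periodic wave, then the interface of every solution becomes infinitely wide along a set of times of density one.

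\subsection{Propagating terraces and spreading speeds}

The next theorem describes the propagation whether or not a single wave exists.

\begin{theo}\label{thB}
Let {\rm (E)} hold. There are states $a_*\le b_*$ and an at most countable family $(U_i)_{i\in I}$ of measurable waves, connecting states $a_i<b_i$ with average speeds $c_i$, that have the following properties. If $a_*<b_*$, we call $(a_*,b_*)$ the \emph{core} and assign to it the speed $0$.
\begin{itemize}
\item[\rm(i)] {\rm(Structure)} The intervals $(a_i,b_i)$ and the core are disjoint, and their lengths add up to $1$. A higher interval is never faster than a lower one. There is a highest interval, with speed $c_{\min}$, and a lowest one, with speed $c_{\max}$. Moreover $\lambda(a_i),\lambda(b_i)\le0$ and $\sum_ic_i^2\le4K$. At any given time and level, $U_i$ is at least as steep as every entire solution.
\item[\rm(ii)] {\rm(Convergence)} For every $\epsilon>0$ there is a compact $G$ with $\nu(G)>1-\epsilon$ such that, for a.e.\ $g$ and every front-like solution $u$ of \eqref{eqg}, there are functions $\xi_i$ with $\xi_i(t)/t\to c_i$ and
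\begin{equation}\label{conv}
u(t,x)-\sum_{i\in I}\big[U_i(g\cdot t,x-\xi_i(t))-a_i(g\cdot t)\big]-(b_*-a_*)(g\cdot t)\,\one_{x<0}\to0
\end{equation}
as $t\to+\infty$ along the visits to $G$. The convergence is uniform in $x\in\R$ if there is no core. Otherwise it is uniform in $|x|\ge\eta t$ for every $\eta>0$.
\item[\rm(iii)] {\rm(Finiteness)} If no state has exponent zero, or if $c_{\min}>0$, or if $c_{\max}<0$, then $I$ is finite and there is no core.
\item[\rm(iv)] {\rm(Spreading speeds)} For a.e.\ $g$, every front-like solution and every $\alpha\in(0,\delta_0)$,
$$\lim_{t\to+\infty}\frac{\ell_\alpha(u(t))}t=c_{\min},\qquad \lim_{t\to+\infty}\frac{r_\alpha(u(t))}t=c_{\max},$$
with no restriction on the times $t$.
\end{itemize}
\end{theo}

\begin{rem}{\rm
No decomposition is assumed, and the number of states is arbitrary. A core already occurs for an autonomous $f$ with an interval of zeros on which its primitive is maximal, since solutions then spread diffusively across these levels. We do not describe profiles inside the core, which may also contain degenerate standing waves. Nor do we claim that \eqref{conv} holds along all times.}
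\end{rem}

\subsection{An almost periodic equation without a spreading speed}

Under (A1), one might expect Theorem \ref{thB} (iv) to hold for every $g$ in the hull. Spreading speeds do exist for all almost periodic KPP equations \cite{hs}, and whenever there is an almost periodic wave. In general this expectation is false.

\begin{theo}\label{thC}
There is a smooth $f$ satisfying {\rm (A1)--(A2)} such that every front-like solution of \eqref{main} satisfies
$$\liminf_{t\to+\infty}\frac{r_\alpha(u(t))}t<\limsup_{t\to+\infty}\frac{r_\alpha(u(t))}t\qquad\hbox{for all }\alpha\in(0,\delta_0).$$
\end{theo}

Oscillating speeds were found in \cite{ggn} for slowly varying media, which are not almost periodic. Our example rests on a nonuniformly hyperbolic Riccati equation of the kind discovered by Millionshchikov \cite{mi}; see also Johnson \cite{jo}.

The proofs start from the steepest solutions, obtained from step data given in the remote past. This idea comes from \cite{kpp} and was developed in \cite{s04,dgm,na}. The difficulty here is that these solutions depend only measurably on $g$, and their widths are not known to be bounded or even integrable. The main new steps are the control of their end states (Lemmas \ref{expo} and \ref{env}), the existence of their speeds (Lemma \ref{speed}), and the strict gain of speed that turns a measurable wave into a uniform one (Section 4.2). Section 2 collects the tools. Theorems \ref{thB}, \ref{thA} and \ref{thC} are proved in Sections 3, 4 and 5, respectively.

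\section{Preliminary}

In Sections 2--4 we assume (E), and all solutions take values in $[0,1]$. We often omit $g$ from the notation. The words ``by symmetry'' refer to the change $(u,x)\mapsto(1-u,-x)$. By parabolic estimates, a solution starting at time $s$ satisfies $|u_x|\le C(1+(t-s)^{-1/2})$, and $u_x,u_{xx}$ are bounded and H\"older continuous for $t\ge s+1$, uniformly in $u$ and $g$. We denote by $H^\tau$ the solution of \eqref{eqg} with $H^\tau(-\tau,x)=\one_{x<0}$, and put $H=H^0$.

\subsection{Comparison estimates}

For two solutions $u,v$, any $M>0$ and any $\mu\in\R$, the comparison principle gives
\begin{equation}\label{exp}
u(s,x)\le v(s,x)+M\me^{-\mu x}\ \hbox{ on }\R\quad\Longrightarrow\quad u(t,x)\le v(t,x)+M\me^{(\mu^2+K)(t-s)-\mu x}\ \hbox{ for }t\ge s.
\end{equation}
Take $\mu=\pm1$, and let one of the two solutions be the ODE solution starting from $\alpha$ or $1-\alpha$. We find that, for $\alpha,\alpha'\in(0,\delta_0)$, there are $C$ and $\tau\ge1$ such that
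\begin{equation}\label{edge}
r_{\alpha'}(u(t))\le r_\alpha(u(s))+C(t-s),\quad \ell_{\alpha'}(u(t))\ge\ell_\alpha(u(s))-C(t-s)\quad\hbox{for }t\ge s+\tau .
\end{equation}
If $\alpha'=\alpha$, one can take $\tau=1$.

Fix a smooth $\chi:[0,1]\to[0,1]$ that is symmetric about $1/2$, nonincreasing on $[0,1/2]$, equal to $1$ on $[0,\delta_0/2]$ and to $0$ on $[\delta_0,1-\delta_0]$. Fix $\delta\in(0,\delta_0/4)$ with $\delta|\chi'|\le1/2$, and write $\ell=\ell_\delta$, $r=r_\delta$. The following variant of the Fife--McLeod super-solution needs no lower bound on the slope of $v$.

\begin{lem}\label{sup}
There is $C_0>0$ with the following property. Let $u,v$ be solutions for $t\ge s$, with $v$ nonincreasing in $x$, and let $0<q\le\delta$. If $\pm(u-v)\le q\chi(v)$ at time $s$, then
$$\pm\big(u(t,x)-v(t,x\mp C_0q)\big)\le q\me^{-\gamma(t-s)}\quad\hbox{for }t\ge s,\ x\in\R.$$
\end{lem}

\begin{proof}
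By symmetry we treat the upper sign. Extend $g$ by $-\gamma(u-1)$ for $u>1$. Put $\tilde q=q\me^{-\gamma(t-s)}$ and $\bar u=v+\tilde q\chi(v)$, where $v$ is evaluated at $(t,x-\xi(t))$ and $\xi(s)=0$. Then
$$\bar u_t-\bar u_{xx}-g(t,\bar u)=\big[g(t,v)-g(t,\bar u)-\gamma\tilde q\chi\big]+\tilde q\chi'g(t,v)+|v_x|\big[(1+\tilde q\chi')\xi'-\tilde q\chi''|v_x|\big].$$
Where $\chi(v)>0$, the values $v$ and $\bar u$ both lie in $[0,\delta_0]$ or both lie in $[1-\delta_0,\infty)$. Hence the first term is nonnegative. So is the second, because $\chi'g\ge0$. The third is nonnegative for $\xi'=C\tilde q\,(1+(t-s)^{-1/2})$ with $C$ large. This choice gives $0\le\xi\le C_0q$, and the comparison principle concludes.
\end{proof}

Suppose that, at time $s$, two solutions $u,v$ are both $\ge1-\delta$ to the left of an interval of length $W$, and $\le\delta$ to its right. Comparing each of them with translates of $H^{-s}$ by Lemma \ref{sup}, we get
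\begin{equation}\label{sand}
v(t,x+L)-2\delta\me^{-\gamma(t-s)}\le u(t,x)\le v(t,x-L)+2\delta\me^{-\gamma(t-s)},\qquad L=W+2C_0\delta .
\end{equation}
By \eqref{exp}, this applies, with some $s$ and $L$, to any two front-like solutions.

We also need a version of the sliding method (compare \cite{bh}).

\begin{lem}\label{slide}
Let $\cU,V$ be entire solutions of \eqref{eqg} with $\cU_x<0$ and $\cU(t,x+L)\le V(t,x)\le\cU(t,x-L)$. Suppose that there are $\mu\ge0$, $S\ge1$ and points $(t_n,x_n)$ such that $U_n=\cU(t_n,x_n+\cdot)$ and $V_n=V(t_n,x_n+\cdot)$ satisfy the following.
\begin{itemize}
\item[\rm(a)] $U_n'(0)\le-1/S$, and $\me^{\mu x}U_n'(x)\to0$ as $|x|\to\infty$, uniformly in $n$.
\item[\rm(b)] If $|s|\le L+1$, $0<q\le1/S$ and $\pm(V_n(x)-U_n(x-s))\le q\me^{-\mu x}\one_{|x|\ge S}$ on $\R$ for infinitely many $n$, then $\pm(V(t,x)-\cU(t,x-s\mp Sq))\le0$ on $\R^2$.
\end{itemize}
Then $V$ is a spatial translate of $\cU$.
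\end{lem}

\begin{proof}
Let $s_-\le s_+$ be the optimal numbers with $\cU(t,x-s_-)\le V(t,x)\le\cU(t,x-s_+)$ on $\R^2$, and suppose that $s_-<s_+$. Along a subsequence, $U_n$ and $V_n$ converge to time slices $U_\infty,V_\infty$ of entire solutions of a limiting equation, and $U_\infty$ is monotone and nonconstant. By the strong maximum principle, $V_\infty$ touches at most one of $U_\infty(\cdot-s_\pm)$. Assume that $V_\infty<U_\infty(\cdot-s_+)$; the other case is analogous. By (a), there is $N\ge S$ such that
$$U_n(x-s_+)-U_n(x-s_++h)\le \frac h{2S}\me^{-\mu x}\quad\hbox{for }|x|\ge N,\ 0<h<1 .$$
For a small $h$ and infinitely many $n$, we also have $V_n\le U_n(\cdot-s_++h)$ on $[-N,N]$. Then (b) gives $V(t,x)\le\cU(t,x-s_++h/2)$, contrary to the choice of $s_+$.
\end{proof}

\subsection{The maximal slope}

For $\tau>0$ and $v\in(0,1)$, let $y_\tau$ be the point where $H^\tau(0,y_\tau)=v$, and set
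$$p_\tau(g,v)=-H^\tau_x(0,y_\tau)>0,\qquad p_\tau(g,0)=p_\tau(g,1)=0 .$$
The function $p_\tau$ is continuous, and $H^\tau_x=-p_{\tau+t}(g\cdot t,H^\tau)$. The distance between two levels of $H^\tau(0,\cdot)$ is the integral of $1/p_\tau$ between them.

We use the following case of the zero number principle \cite{an}, \cite[Section 2]{dgm}. Let $w$ be a bounded solution of $w_t=w_{xx}+\beta w$, with $\beta$ bounded, that is initially nonnegative to the left of some point and nonpositive to its right. Then at no later time are there $x_1<x_2$ with $w(t,x_1)<0<w(t,x_2)$. Applying this to $H^\tau(t,x-y)-u(t,\pm x)$, we obtain
\begin{equation}\label{steep}
|u_x(0,x)|\le p_\tau(g,u(0,x))\quad\hbox{for every solution $u$ of \eqref{eqg} on }[-\tau,0].
\end{equation}
In particular $p_\tau$ is nonincreasing in $\tau$. Since $\partial_v(p_\tau^2)=2H^\tau_{xx}$ is bounded for $\tau\ge1$, the limit
$$P(g,v)=\lim_{\tau\to\infty}p_\tau(g,v)$$
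is uniform in $v$. Thus $P$ is Borel, and continuous in $v$. Let $Z(g)=\{v\in[0,1]:P(g,v)=0\}$.

\begin{lem}\label{pull}
Let $g\in\Omega$.
\begin{itemize}
\item[\rm(i)] If $v$ lies in a component $J$ of $[0,1]\setminus Z(g)$, then $H^\tau(t,x+y_\tau)$ converges locally uniformly, as $\tau\to\infty$, to an entire solution $\cU$ with $\cU_x=-P(g\cdot t,\cU)<0$ and $\cU(0,\R)=J$.
\item[\rm(ii)] The flow of $z'=g(t,z)$ maps $Z(g)$ onto $Z(g\cdot t)$.
\item[\rm(iii)] $1/P(g,\cdot)$ is not integrable on any one-sided neighborhood of a point of $Z(g)$.
\end{itemize}
\end{lem}

\begin{proof}
Any subsequential limit $\cU$ satisfies $\cU_x=-P(g\cdot t,\cU)$ and $\cU_x(0,0)<0$. Hence $\cU_x<0$ everywhere, by the strong maximum principle and forward uniqueness. The limits $\cU(t,\pm\infty)$ solve the ODE, and they belong to $Z(g\cdot t)$ because $\cU_x(t,\pm\infty)=0$. So $\cU(t,\R)$ is a component of the complement of $Z(g\cdot t)$, and it is the image of $J$ under the flow. This holds for all $g$, $J$ and $t\in\R$, which proves (ii).

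Two subsequential limits have the same range and the same slope function at each time. They therefore differ by a shift, which is constant by forward uniqueness and vanishes at $t=0$. This proves (i).

Since $\cU(0,\cdot)$ maps $\R$ onto $J$, the integral of $1/P$ diverges at both ends of $J$. A one-sided neighborhood of a zero either lies in $Z(g)$ or contains an end portion of some component. This proves (iii).
\end{proof}

\section{Propagating terraces in ergodic environments}

This section contains the proof of Theorem \ref{thB}. A \emph{platform} is a state $a$ with $a(g)\in Z(g)$ a.e. Two platforms $a<b$ are \emph{adjacent} if $(a(g),b(g))\cap Z(g)=\emptyset$ a.e. In that case, Lemma \ref{pull} with $v=(a+b)/2$ gives entire solutions
$$\cU^g(t,x)=U(g\cdot t,x-X(t,g)),$$
where $U$ is a measurable wave connecting $a$ and $b$. By \eqref{steep}, no entire solution is steeper. We define $Y(t,g)$ by $H(t,Y(t,g))=(a+b)(g\cdot t)/2$.

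\subsection{Properties of platforms}

\begin{lem}\label{expo}
Every platform $a$ satisfies $\lambda(a)\le0$.
\end{lem}

\begin{proof}
By (A2) we may assume that $a$ is intermediate. Fix $\kappa>0$, and for $t\ge1$ put
$$w=H-a(g\cdot t),\qquad E=\kappa^2w^2+w_x^2,\qquad m(t)=\min\Big\{\frac{\kappa^2\delta_0^2}2,\ \inf_xE(t,x)\Big\}.$$
Since $w_x<0$ and $|w(t,\pm\infty)|\ge\delta_0$, the function $m$ is positive and locally Lipschitz. The infimum is attained whenever $m<\kappa^2\delta_0^2/2$. At a minimum point, $E_x=0$ gives $w_{xx}=-\kappa^2w$, so that $\kappa^2w_x^2+w_{xx}^2=\kappa^2E$. Using also $E_{xx}\ge0$, we get there
$$E_t\ge2\kappa^2w\big(g(t,H)-g(t,a)\big)+2g_u(t,H)w_x^2-2\kappa^2E\ge2\big(g_u(t,a)-K|w|-\kappa^2\big)E .$$
Consequently, for a large constant $C_\kappa$,
$$(\log m)'\ge2g_u(t,a(g\cdot t))-2\kappa^2-C_\kappa\sqrt m\quad\hbox{for a.e. }t\ge1.$$
(On the set where $m=\kappa^2\delta_0^2/2$, this holds because $m'=0$ a.e.) Evaluating $E$ at the zero of $w$ shows that $\sqrt{m(t)}\le p_\tau(g\cdot t,a(g\cdot t))$ for $t\ge\tau$. As $m$ is bounded above, Birkhoff's theorem yields
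$$2\lambda(a)-2\kappa^2\le C_\kappa\int_\Omega p_\tau(g,a(g))\,d\nu .$$
Let $\tau\to\infty$, and then $\kappa\to0$.
\end{proof}

We call a platform $a<1$ \emph{sharp from above} if there is $\mu>0$ such that, for a.e.\ $g$, the point $a(g)$ is the lower end of a component of $[0,1]\setminus Z(g)$ whose profile satisfies $\cU(0,x)-a(g)=O(\me^{-\mu x})$ as $x\to+\infty$. For fixed $\mu$, the set of such $g$ is forward invariant by \eqref{exp}, so it has measure $0$ or $1$. If $a$ is sharp from above, then $b=\min(Z\cap(a,1])$ is an adjacent platform, by Lemma \ref{pull} (ii). \emph{Sharp from below} is defined by symmetry.

\begin{lem}\label{env}
Let $a<1$ be a platform, $\mu>0$, and $M(t)=\max_x\me^{\mu x}(H(t,x)-a(g\cdot t))$.
\begin{itemize}
\item[\rm(i)] For every platform $b>a$, we have $\limsup_{t\to+\infty}t^{-1}\log M(t)\le\mu^2+K\int(b-a)\,d\nu$ a.e.
\item[\rm(ii)] If $a$ is not sharp from above, then $\lambda(a)=0$, and $(H(t,\eta t)-a(g\cdot t))^+\to0$ a.e.\ for every $\eta>0$.
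\end{itemize}
\end{lem}

\begin{proof}
In case (i) let $e=b-a$. In case (ii) let $e$ be any constant in $(0,\delta_0)$. We claim that there is a measurable and a.e.\ finite function $\tau(g)$ such that $H-a\le e$ at every maximum point, whenever $t\ge\tau(g\cdot t)$.

This is obvious if $a+e=1$. Otherwise, for a.e.\ $g$ there is $s\in(0,e)$ with
$$s\exp\Big(\mu\int_{a+s}^{a+e}\frac{dv}{P(g,v)}\Big)>1 .$$
If $Z(g)$ meets $(a,a+e]$, this follows from Lemma \ref{pull} (iii). If not, we are in case (ii), and it follows from the unboundedness of $\me^{\mu x}(\cU(0,x)-a)$. By monotone convergence, the inequality persists with $p_\tau$ in place of $P$ for $\tau\ge\tau(g)$. Hence, for $t\ge\tau(g\cdot t)$, the points $x_s,x_e$ where $H-a$ equals $s,e$ satisfy $s\me^{\mu x_s}>\me^{\mu x_e}$. The maximum is therefore attained only to the right of $x_e$, as claimed.

The function $M$ is positive and locally Lipschitz, since $H$ has Gaussian decay. At a maximum point, $w=H-a$ satisfies $w_x=-\mu w$ and $w_{xx}\le\mu^2w$. Thus, for a.e.\ $t$,
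$$(\log M)'\le\mu^2+g_u(t,a(g\cdot t))+Ke(g\cdot t)+K\one_{\tau(g\cdot t)>t}.$$
The upper time average of the last term is at most $K\nu(\tau>n)$ for every $n$, so it vanishes. We obtain
$$\limsup_{t\to+\infty}t^{-1}\log M(t)\le\mu^2+\lambda(a)+K\int e\,d\nu .$$
Together with Lemma \ref{expo}, this gives (i).

In case (ii), let $e\to0$. By \eqref{exp}, $H(t,-(K+2)t)\to1$, so $\mu^2+\lambda(a)\ge-\mu(K+2)$ for every $\mu>0$. Hence $\lambda(a)=0$. The choice $\mu=\eta/2$ then gives $H(t,\eta t)-a\le\me^{-\eta^2t/4+o(t)}$.
\end{proof}

\subsection{Speeds and rigidity of the waves}

\begin{lem}\label{speed}
Let $a<b$ be adjacent platforms, with $a$ sharp from above or $b$ sharp from below. Then $X(t,g)/t$ and $Y(t,g)/t$ converge essentially to the same constant $c$, and $c^2\le4K\int(b-a)\,d\nu$. If $c>0$, then $a$ is sharp from above.
\end{lem}

\begin{proof}
To prove the convergence, we may assume by symmetry that $a$ is sharp from above, with rate $\mu$. Define
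$$R_0(g)=\sup_x\big\{x+\mu^{-1}\log(U(g,x)-a(g))\big\},\qquad R(t,g)=X(t,g)+R_0(g\cdot t).$$
Then $R(t,g)-R(0,g)$ is an additive cocycle. It is bounded above for $0\le t\le1$ by \eqref{exp}. It is also bounded below, because $w=\cU-a$ is positive and decreasing in $x$, so that $w(t,x)\ge\frac12\me^{-Kt}w(0,x)$. By Birkhoff's theorem there is a constant $c$ with
\begin{equation}\label{birk}
\frac{X(t,g)+R_0(g\cdot t)}t\to c\quad\hbox{as }t\to\pm\infty,\hbox{ for a.e. }g.
\end{equation}
This settles the claim on $X$.

Put $D=Y-X$. By Egorov's theorem and Lemma \ref{pull} (i), there are a compact set $G$ of measure arbitrarily close to $1$ and a constant $M\ge1$ with the following properties. On $G$ we have $|R_0|\le M$, $b-a\ge2/M$ and $U-a\le M\me^{-\mu x}$. Moreover, for each $T>0$,
\begin{equation}\label{small}
\sup_{0\le t\le T}|D(s+t)-D(s)|\to0\quad\hbox{as }s\to+\infty\hbox{ along the visits to }G.
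\end{equation}
We claim that
\begin{equation}\label{dom}
|D(t)-D(s)|\le C(1+t-s)\quad\hbox{for all visits }0<s<t.
\end{equation}
For $X$, such a bound follows from the bound on the cocycle. As for $Y$, the inequality $p_t\ge P$ shows that at every visit
\begin{equation}\label{tail}
H(t,x)-a(g\cdot t)\le M\me^{-\mu(x-Y(t))}\quad\hbox{on }\R.
\end{equation}
Using \eqref{tail} at time $s$, together with \eqref{exp}, we get $Y(t)\le Y(s)+C(1+t-s)$. Next, compare $H$ by \eqref{exp} with the ODE solution that equals $(a+b)/2$ at time $s$. This gives
$$H(t,x)-a(g\cdot t)\ge M^{-1}\me^{-K(t-s)}-\me^{(1+K)(t-s)+x-Y(s)}.$$
At $x=Y(s)-(1+2K)(t-s)-\log(2M)$, the right side equals $\me^{-K(t-s)}/(2M)$. Now \eqref{tail} at time $t$ yields $Y(t)\ge Y(s)-C(1+t-s)$, and \eqref{dom} is proved.

Let $s_0>0$ be a visit, and let $s_{k+1}$ be the first visit in $[s_k+1,\infty)$. Fix $T\ge4$. If $s_{k+1}-s_k>T$, then at least a quarter of $[s_k,s_{k+1}]$ consists of visits to
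$$B_T=\{g:g\cdot t\notin G\hbox{ for all }t\in[0,T/2]\}.$$
We use \eqref{small} for the steps of length at most $T$, and \eqref{dom} for the others. By Birkhoff's theorem, $\limsup_k|D(s_k)|/s_k\le8C\nu(B_T)$ a.e. By ergodicity, $\nu(B_T)\to0$ as $T\to\infty$. Every later visit lies in some $[s_k,s_k+1)$, so $Y(t)/t\to c$ along the visits to $G$.

Finally, Lemma \ref{env} (i) gives $\mu c\le\mu^2+K\int(b-a)\,d\nu$ for all $\mu>0$, and by symmetry for all $\mu<0$. This is the bound on $c^2$. The last assertion follows from Lemma \ref{env} (ii).
\end{proof}

A wave as in Lemma \ref{speed} is called \emph{nondegenerate} if $c\ne0$, or if $\lambda(a)<0$ and $\lambda(b)<0$.

\begin{lem}\label{liou}
Let $U$ be a nondegenerate wave. For a.e.\ $g$, every entire solution $V$ of \eqref{eqg} lying between two spatial translates of $\cU^g$ is itself such a translate.
\end{lem}

\begin{proof}
If both exponents are negative, let $\mu=0$. Otherwise we may assume by symmetry that $c>0$. Then $a$ is sharp from above, and we take $\mu\in(0,c)$ smaller than the corresponding rate. In both cases, interior estimates give $\me^{\mu x}U_x(g,x)\to0$ as $|x|\to\infty$. By Lemma \ref{expo}, there is $\epsilon>0$ with
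$$\Lambda+3\epsilon<\mu c,\qquad\hbox{where }\Lambda=\mu^2+\max\{\lambda(a),\lambda(b)\}.$$
It suffices to treat solutions with $\cU(t,x+L)\le V(t,x)\le\cU(t,x-L)$ for a fixed integer $L$. We first prove a stability estimate with a measurable constant.

Let $\beta(t,x)$ be the maximum of $g_u(t,\cdot)$ on $[\cU(t,x+L+2),\cU(t,x-L-2)]$, and let $\psi$ solve $\psi_t=\psi_{xx}+\beta\psi$ with $\psi(0,x)=\me^{-\mu x}$. For $|s|\le L+2$, the positive and negative parts of $V-\cU(\cdot,\cdot-s)$ are sub-solutions of this linear equation. As $x\to+\infty$,
$$\me^{\mu x}\psi(T,x)\to\exp\Big(\mu^2T+\int_0^Tg_u(t,a(g\cdot t))\,dt\Big),$$
and the same holds at $-\infty$ with $b$ in place of $a$. By Birkhoff's theorem, we can therefore choose $T\geq1$, $M>0$ and a compact $G$ with $2K\nu(\Omega\setminus G)<\epsilon$ such that
$$\psi(T,x)\le\me^{(\Lambda+\epsilon)T-\mu x}+M\min_{|s|\le L+2}|\cU_x(T,x-s)|\quad\hbox{for }x\in\R,\ g\in G,$$
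and such that $X(t)/t\to c$ along the visits to $G$. Thus, if $V(\tau,x)\le\cU(\tau,x-s)+q\me^{-\mu x}$ at a visit $\tau$, then
\begin{equation}\label{blk}
V(\tau+T,x)\le\cU(\tau+T,x-s')+q\me^{(\Lambda+\epsilon)T-\mu x},\qquad s'=s+Mq\me^{-\mu X(\tau)},
\end{equation}
provided that $|s|,|s'|\le L+2$.

Let $\tau_0$ be the first visit in $[0,\infty)$, and $\tau_{j+1}$ the first visit in $[\tau_j+T,\infty)$. Apply \eqref{blk} across each $[\tau_j,\tau_j+T]$, and \eqref{exp} otherwise. The times outside these blocks are not visits, and $\mu^2+K\le\Lambda+2K$. By Birkhoff's theorem, an initial error $q\me^{-\mu x}$ has therefore grown at time $t$ to at most $A(g)q\me^{(\Lambda+2\epsilon)t-\mu x}$, with $A$ measurable and finite a.e. The shifts add up to at most
$$MA(g)\,q\sum_j\me^{(\Lambda+2\epsilon)\tau_j-\mu X(\tau_j)},$$
and this series converges a.e. Hence there is a measurable $S(g)\geq1$, finite a.e.\ and independent of $V$, such that for $|s|\le L+1$ and $0<q\le1/S$,
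\begin{equation}\label{stab}
\begin{split}
&\pm\big(V(0,x)-\cU(0,x-s)\big)\le q\me^{-\mu x}\ \hbox{ on }\R\\
&\qquad\Longrightarrow\quad\pm\big(V(t,x)-\cU(t,x-s\mp Sq)\big)\le Sq\,\me^{(\Lambda+2\epsilon)t-\mu x}\ \hbox{ for }t\ge0 .
\end{split}
\end{equation}
The lower sign is obtained in the same way as the upper one.

Choose a set $G'$ of positive measure on which $S$ and $1/|U_x(g,0)|$ are bounded, $\me^{\mu x}U_x\to0$ uniformly, and, if $\mu>0$, $R_0$ is bounded. Almost every $g$ has visits $t_n\to-\infty$ to $G'$. Put $x_n=X(t_n)$, so that $\mu x_n/t_n\to\mu c$ by \eqref{birk} (or trivially, if $\mu=0$). When \eqref{stab} is applied from time $t_n$, the error at a fixed point $(t,x)$ is at most
$$\exp\big((\Lambda+2\epsilon)(t-t_n)-\mu(x-x_n)\big),$$
which tends to $0$. Lemma \ref{slide} therefore applies.
\end{proof}

\subsection{Proof of Theorem \ref{thB}}

\emph{Step 1: construction.} Let $\alpha_0=0$. As long as $\alpha_k$ is the lower end of a nondegenerate wave, let $\alpha_{k+1}$ be its upper end. Put $a_*=\sup_k\alpha_k$. Next let $\beta_0=1$. As long as $\beta_k>a_*$ and $\beta_k$ is the upper end of a nondegenerate wave, let $\beta_{k+1}$ be its lower end. Put $b_*=\inf_k\beta_k$. Since $Z(g)$ is closed, $a_*$ and $b_*$ are platforms, and $a_*\le b_*$. Let $(U_i)_{i\in I}$ be the waves used in this procedure, and $Y_i$ the corresponding positions in $H$. The lengths add up to $1$ by construction, and Lemma \ref{speed} gives $\sum c_i^2\le4K$.

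We claim that, if $a_*<b_*$, then for every $\eta>0$
\begin{equation}\label{core}
(H(t,\eta t)-a_*(g\cdot t))^+\to0\quad\hbox{and}\quad(b_*(g\cdot t)-H(t,-\eta t))^+\to0\quad\hbox{essentially.}
\end{equation}
If the sequence $(\alpha_k)$ is infinite, some wave below $a_*$ has speed less than $\eta$, and the first limit follows. If it is finite and $a_*$ is not sharp from above, we use Lemma \ref{env} (ii). In the remaining case, the wave above $a_*$ is degenerate, so it has speed $0$, and we use Lemma \ref{speed} together with Lemma \ref{pull} (i) and Egorov's theorem. The second limit is proved in the same way.

\emph{Step 2: proof of {\rm(i)} and {\rm(iii)}.} Since $H$ is decreasing in $x$, the order of the speeds follows from Lemma \ref{speed} and \eqref{core}. The states $0$ and $1$ have negative exponents, so they are sharp by Lemma \ref{env} (ii). The wave adjacent to either of them is then one of the $U_i$, or else lies in the core. Hence there are a lowest and a highest interval. With Lemma \ref{expo} and \eqref{steep}, this proves (i).

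If no state has exponent zero, then all platforms have negative exponents and are sharp, and all waves between adjacent platforms are nondegenerate. The sequence $(\alpha_k)$ cannot be infinite, since its limit would not be sharp from below. So it reaches $1$. The other cases of (iii) follow from (i).

\emph{Step 3: proof of {\rm(ii)}.} By the theorems of Lusin and Egorov, there is a compact $G$ with $\nu(G)>1-\epsilon$ and the following properties.
\begin{itemize}
\item For each $i$, the maps $a_i$, $b_i$ and $g\mapsto\cU_i^g\in C_{loc}(\R^2)$ are continuous on $G$, the convergence to $\cU_i^g$ in Lemma \ref{pull} (i) is uniform on $G$, and the conclusion of Lemma \ref{liou} holds at every point of $G$.
\item The series $\sum(b_i-a_i)$ converges uniformly on $G$.
\item The limits $Y_i/t\to c_i$, and \eqref{core} if there is a core, hold along the visits to $G$.
\end{itemize}
Let $u$ be front-like, so that \eqref{sand} holds with $v=H$. Take any visits $t_n\to+\infty$. Along a subsequence, $g\cdot t_n\to g'\in G$, and $H(t_n+t,Y_i(t_n)+x)\to\cU_i^{g'}(t,x)$. By \eqref{sand} and Lemma \ref{liou}, every limit of $u(t_n+t,Y_i(t_n)+x)$ equals $\cU_i^{g'}(t,x-s)$ for some $|s|\le L$. Let $\xi_i(t)$ minimize $|u(t,Y_i(t))-U_i(g\cdot t,Y_i(t)-\xi)|$ over $|\xi-Y_i(t)|\le L$. Then, along the visits,
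\begin{equation}\label{loc}
\sup_{|x-Y_i(t)|\le N}|u(t,x)-U_i(g\cdot t,x-\xi_i(t))|\to0\quad\hbox{for every }N.
\end{equation}
Moreover $Y_i-Y_j\to+\infty$ whenever $U_i$ lies below $U_j$, since the two waves have disjoint ranges.

Given $\epsilon'>0$, choose a finite $I'\subset I$ such that the other waves have total height less than $\epsilon'$ on $G$. Regard each $U_i$, $i\in I'$, as located at $Y_i(t)$, and the core as located at $0$. If there is a core, consider only $|x|\ge\eta t$. Let $N$ and then the visit $t$ be large.

Suppose that $|x-Y_i(t)|\ge N$ for all $i\in I'$. By the monotonicity of $H$, its local convergence, \eqref{core} and \eqref{sand}, the value $u(t,x)$ lies, up to an error $\epsilon'$, above all the intervals located to the right of $x$ and below all those located to its left. So it is within $2\epsilon'$ of the total length of the former. The same is true of the function subtracted from $u$ in \eqref{conv}.

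Suppose instead that $|x-Y_i(t)|\le N$ for some $i\in I'$. If there is a core, then $c_i$ is nonzero and has the sign of $x$, so the core lies below $U_i$ exactly when $x<0$. In all cases, the subtracted function is within $2\epsilon'$ of $U_i(g\cdot t,x-\xi_i(t))$, and \eqref{loc} applies. This proves (ii).

\emph{Step 4: proof of {\rm(iv)}.} The lowest interval contains $(0,\delta_0)$, so (ii) gives $r_\alpha(u(t))/t\to c_{\max}$ along the visits to $G$. These visits have a positive density. Hence, for large $t$, there are visits $s\le t-1$ and $s'\ge t+1$ with $s'-s=o(t)$. By \eqref{edge},
$$r_\alpha(u(s'))-o(t)\le r_\alpha(u(t))\le r_\alpha(u(s))+o(t).$$
This gives the limit for $r_\alpha$. The argument for $\ell_\alpha$ is the same. \qed

\section{Existence of almost periodic traveling waves}

We now assume (A1)--(A2). By unique ergodicity and approximation from below by continuous functions, every bounded lower semicontinuous $\varphi:\Omega\to\R$ satisfies
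\begin{equation}\label{ue}
\liminf_{t\to+\infty}\ \inf_{g\in\Omega}\frac1t\int_0^t\varphi(g\cdot s)\,ds\ge\int_\Omega\varphi\,d\nu .
\end{equation}

\subsection{Properties of the invasion speeds}

Write $\ell^a_t(g)=\ell(H_a^+(t))$ and $r^a_t(g)=r(H_a^-(t))$. By \eqref{exp}, both are bounded in absolute value by $Ct$ for $t\ge1$.

\begin{lem}\label{block}
There are $t_1,C_1>0$ with the following property. Let $g_n\to g$ in $\Omega$, $a(g)\in[\delta_0,1-\delta_0]$ and $T\ge1$. Let $u_n$ be solutions for $g_n$, nonincreasing in $x$, such that $u_n(0,x)\ge1-\delta$ for $x<0$ and $\liminf_nu_n(0,x)\ge a(g)$ for every $x$. Then
$$\liminf_{n\to\infty}\ell(u_n(T+t_1))\ge\ell_T^a(g)-C_1 .$$
\end{lem}

\begin{proof}
Let $v$ solve \eqref{eqg} with data $(1-\delta)\one_{x<0}+a(g)\one_{x\ge0}$. Lemma \ref{sup} gives $\ell_{2\delta}(v(T))\ge\ell^a_T(g)-C_0\delta$. Then \eqref{edge} gives $\ell_{\delta/2}(v(T+t_1))\ge\ell_T^a(g)-C_1$, for suitable $t_1$ and $C_1$. Finally, $\liminf_nu_n\ge v$ by comparison and continuous dependence.
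\end{proof}

\begin{lem}\label{inv}
The limits \eqref{cpm} exist and are independent of $\alpha$. Moreover:
\begin{itemize}
\item[\rm(i)] $\liminf_{t\to+\infty}\inf_\Omega\ell_t^{\theta_-}/t\ge c^+(\theta_-)$ and $\limsup_{t\to+\infty}\sup_\Omega r_t^{\theta_+}/t\le c^-(\theta_+)$;
\item[\rm(ii)] every intermediate platform $a$ satisfies $c^+(a)\le c^-(a)$.
\end{itemize}
\end{lem}

\begin{proof}
Put $T'=T+t_1$ and $m_t=\int\ell_t^a\,d\nu$. Since $H_a^+\ge a$, Lemma \ref{block} with a constant sequence gives
\begin{equation}\label{super}
\ell^a_{s+T'}(g)\ge\ell^a_s(g)+\ell^a_T(g\cdot s)-C_1\quad\hbox{for }s,T\ge1 .
\end{equation}
Hence $\liminf_t m_t/t\ge(m_T-C_1)/T'$ for every $T$, and so $m_t/t$ converges. By \eqref{edge}, every level $\alpha$ gives the same limit. The case of $c^-$ follows by symmetry.

(i) We argue as in the semi-uniform ergodic theorem of \cite{fu}. For $a=\theta_-$, inequality \eqref{super} holds for every $g$, and $\ell_T^a$ is lower semicontinuous because $\theta_-$ is. Integrating \eqref{super} over $s\in[1,t]$ and using \eqref{edge}, we get
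$$T'\ell^a_{t+T'+1}(g)\ge\int_1^t\big(\ell^a_T(g\cdot s)-C_1\big)\,ds-C_T .$$
Apply \eqref{ue} and let $T\to\infty$. The second inequality follows by symmetry.

(ii) By Lemma \ref{pull} (iii), the distance between the levels $1-\delta$ and $a(g)$ of $H^s(0,\cdot)$ tends to infinity with $s$. Lemma \ref{block} therefore gives, for a.e.\ $g$,
$$\liminf_{s\to\infty}\big[\ell(H^s(T'))-\ell(H^s(0))\big]\ge\ell_T^a(g)-C_1 .$$
The bracket is bounded below by \eqref{edge}. Its integral is $h(s+T')-h(s)$, where $h(s)=\int\ell(H(s))\,d\nu$. By Fatou's lemma, $\liminf_t h(t)/t\ge(m_T-C_1)/T'$ for every $T$. Thus $\liminf_t h(t)/t\ge c^+(a)$. By symmetry, $\limsup_t t^{-1}\int r(H(t))\,d\nu\le c^-(a)$. Since $\ell(H(t))\le r(H(t))$, (ii) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thA}}

Clearly (a) implies (b). Also (e) implies (d), because comparison gives $c^+(a)\ge c^+(\theta_-)$ and $c^-(a)\le c^-(\theta_+)$. It remains to prove three implications.

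\medskip
\emph{Step 1: each of {\rm(b)} and {\rm(d)} implies {\rm(c)}.} Since $0$ is sharp from above, it suffices to show that there is no intermediate platform. Under (d), this follows from Lemmas \ref{expo} and \ref{inv} (ii).

Under (b), consider the closed sets
$$F_\tau=\Big\{g\in\Omega:\int_{\delta_0}^{1-\delta_0}\frac{dv}{p_\tau(g,v)}\le M\Big\},$$
which decrease with $\tau$. By \eqref{steep}, $f\cdot t\in F_\tau$ for all times $t\ge\tau$ in the set described in (b). Applying \eqref{ue} to the indicator of $\Omega\setminus F_\tau$, we see that $\nu(F_\tau)$ is at least the upper density of that set. So $\bigcap_\tau F_\tau$ has positive measure. On this intersection, $Z(g)$ does not meet $[\delta_0,1-\delta_0]$, by Lemma \ref{pull} (iii). This excludes intermediate platforms.

\medskip
\emph{Step 2: {\rm(c)} implies {\rm(e)}.} By \eqref{steep}, the platforms $0$ and $1$ are adjacent. Let $\cU$ be the corresponding steepest wave, and $c$ its speed. By symmetry, it suffices to prove that $c^+(\theta_-)>c$.

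Fix a typical $g$, and let $v$ be the solution with data $\max\{\cU(0,\cdot),\theta_-(g)\}$. Then $v(1,\cdot)>\cU(1,\cdot)$. Choose $N$ such that $\chi(\cU(1,x))=1$ and $|\cU_x(1,x)|\le1/(4C_0)$ for $|x|\ge N-1$. Choose a rational $h\in(0,1)$ so small that $q_1:=h/(2C_0)\le\delta$ and $v(1,\cdot)>\cU(1,\cdot-h)$ on $[-N,N]$. Outside this interval, $v(1,\cdot)\ge\cU(1,\cdot-h)-q_1/2$. Hence, for a small rational $q_0\in(0,\delta/2)$, the solution $\tilde v$ with data $\max\{\cU(0,\cdot)-q_0,\theta_-(g)\}$ satisfies
$$\tilde v(1,x)\ge\cU(1,x-h)-q_1\chi(\cU(1,x-h))\quad\hbox{on }\R.$$
By Lemma \ref{sup}, there is $\tau=\tau(h,q_0)\geq1$ such that
\begin{equation}\label{gain}
\tilde v(t,x)\ge\cU(t,x-h/2)-q_0\quad\hbox{for all }t\ge\tau,\ x\in\R.
\end{equation}
There are countably many pairs $(h,q_0)$, so one pair works for all $g$ in a compact set $G$ of positive measure.

Now let $u=H^+_{\theta_-}$. We have $u\ge\theta_-$ at all times. By \eqref{sand}, we also have $u(t,x)\ge H(t,x)\ge\cU(t,x+L)-q_0$ for large $t$. Take a large visit $s_0$ to $G$, and let $s_{k+1}$ be the first visit in $[s_k+\tau,\infty)$. By \eqref{gain} and induction,
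$$u(t,x)\ge\cU(t,x+L-kh/2)-q_0\quad\hbox{for }t\ge s_k .$$
Birkhoff's theorem gives $\liminf_k k/s_k\ge\nu(G)/\tau$. With $\kappa=h\nu(G)/(4\tau)$, it follows that, for a.e.\ $g$ and large $t$,
$$\ell_t^{\theta_-}(g)\ge X(t,g)+\kappa t+\ell_{\delta/2}(U(g\cdot t,\cdot)).$$
After division by $t$, the right side tends to $c+\kappa$ in measure, and the left side is bounded. Therefore $c^+(\theta_-)\ge c+\kappa$.

\medskip
\emph{Step 3: {\rm(e)} implies {\rm(a)}.} For a solution that decreases in $x$ from $1$ to $0$, let $W(t)=r(u(t))-\ell(u(t))$. We claim that there is $n$ such that, for all $g\in\Omega$ and all such solutions,
\begin{equation}\label{shrink}
W(0)\ge n\quad\Longrightarrow\quad W(\tau)\le W(0)-1\ \hbox{ for some }\tau\in[1,n].
\end{equation}
Otherwise there are counterexamples $(g_n,u_n)$, with widths $W_n$. Let $x_n$ be the midpoint of $[\ell(u_n(0)),r(u_n(0))]$. We may assume that $g_n\to g$ and $u_n(0,x_n)\to z$.

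Suppose that $z<\theta_-(g)$. Then there is a fixed $\tau\ge1$ such that, for large $n$, the ODE for $g_n$ brings $u_n(0,x_n)$ below $\delta/2$ at time $\tau$. By \eqref{exp}, $r(u_n(\tau))\le x_n+C$. With \eqref{edge}, this gives $W_n(\tau)\le W_n(0)/2+C$, a contradiction. The case $z>\theta_+(g)$ is symmetric.

Suppose that $\theta_-(g)\le z\le\theta_+(g)$. By (e) and Lemma \ref{inv} (i), there is $T\geq1$ with $\ell_T^{\theta_-}(g)-r_T^{\theta_+}(g)\ge2C_1+2$. Apply Lemma \ref{block} at the rear edge, and its symmetric version at the leading edge. We obtain $\limsup_n[W_n(T+t_1)-W_n(0)]\le-2$, again a contradiction. This proves \eqref{shrink}.

By \eqref{shrink} and \eqref{edge}, the width of $H$ is uniformly bounded along a sequence of times with gaps in $[1,n]$. By \eqref{edge} again, it is at most some $W_1$ for all $t\ge2$ and all $g$. Thus $\int_\delta^{1-\delta}dv/P(g,v)\le W_1$, and $Z(g)$ does not meet $[\delta,1-\delta]$, for every $g\in\Omega$. Every entire ODE solution with values in $(0,1)$ meets $[\delta,1-\delta]$. So $Z(g)=\{0,1\}$ by Lemma \ref{pull} (ii).

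Consequently $\cU^g(t,x)=U(g\cdot t,x-X(t,g))$ is defined for every $g$, with $U(g,0)=1/2$ and with width at most $W_1$ at all times. By \eqref{edge}, we have $|X(t,g)|\le C(1+|t|)$. For each $\alpha$, and with $\tau=\tau(\alpha)$, we also have
$$r_\alpha(\cU(0))\le r(\cU(-\tau))+C_\alpha\le\ell(\cU(-\tau))+W_1+C_\alpha\le\ell(\cU(0))+C_\alpha'.$$
Together with the symmetric bound, this shows that $U(g,-\infty)=1$ and $U(g,+\infty)=0$ uniformly in $g$. It follows that $U_x(g,\pm\infty)=0$ uniformly as well.

We now show that $U$ is continuous in $g$. Let $g_n\to g$, and let $V$ be a limit of $\cU^{g_n}$. It is an entire solution of \eqref{eqg} with $V(0,0)=1/2$ and width at most $W_1$. By \eqref{sand}, for each $s<0$ there is $d_s$ such that
$$\cU^g(t,x-d_s+C)-2\delta\me^{-\gamma(t-s)}\le V(t,x)\le\cU^g(t,x-d_s-C)+2\delta\me^{-\gamma(t-s)}\quad\hbox{for }t\ge s.$$
Evaluating at $(0,0)$ shows that $d_s$ stays bounded as $s\to-\infty$. So $V$ lies between two translates of $\cU^g$. Apply Lemma \ref{slide} with $\mu=0$, $t_n=-n$, and with $x_n$ a point between the two edges where $|\cU^g_x|\ge(1-2\delta)/W_1$. For large $S$, its hypothesis (b) follows from Lemma \ref{sup}, since $\chi(U_n(x-s))=1$ for $|x|\ge S$. Hence $V=\cU^g$.

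Thus $g\mapsto U(g,\cdot)$ is continuous from $\Omega$ to $C^2_{loc}(\R)$. Differentiating $\cU^f(t,X(t,f))=1/2$ gives
$$X'(t,f)=-\frac{U_{xx}(f\cdot t,0)+f(t,1/2)}{U_x(f\cdot t,0)} .$$
A continuous function on the hull is almost periodic along the orbit of $f$. So $\cU^f$ is an almost periodic traveling wave. \qed

\section{Nonexistence of the spreading speed}

This section contains the proof of Theorem \ref{thC}. We place between the two stable states a Riccati equation whose attractor and repeller are distinct almost everywhere, but come arbitrarily close to each other. For typical phases the leading edge then advances at a definite speed. For a residual set of phases, the plateau behind it collapses infinitely often.

\subsection{A Riccati equation}

Examples like the following are known \cite{mi,jo}. We include a construction with the exact properties we need.

\begin{lem}\label{ric}
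There are a minimal translation flow on a compact metrizable abelian group $\Sigma$ and a continuous $Q:\Sigma\to[-1,1]$, smooth along the flow, with the following properties. For every $\omega\in\Sigma$, the equation
\begin{equation}\label{riccati}
z'=Q(\omega\cdot t)-z^2
\end{equation}
has a smallest and a largest entire solution, $z_-(\omega\cdot t)$ and $z_+(\omega\cdot t)$, with values in $[-1,1]$. The gap $d=z_+-z_-$ is positive a.e.\ for the Haar measure, and $z_-$ is not continuous on $\Sigma$.
\end{lem}

\begin{proof}
For a continuous $Q:\R\to[-1,1]$, let $\mathcal E_Q(\psi)=\int(\psi'^2+Q\psi^2)$ for compactly supported $\psi\in H^1(\R)$. Let $E(Q)$ be its infimum over $\|\psi\|_2=1$. If $E(Q)\ge0$, then $\psi''=Q\psi$ is disconjugate. The Riccati equation then has entire solutions, necessarily with values in $[-1,1]$, and the gap between the extreme ones is
\begin{equation}\label{gap}
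d(t)=\inf\{\mathcal E_Q(\psi):\psi(t)=1\}.
\end{equation}
Indeed, the minimum over functions supported in $[t-s,t+s]$ is the difference at time $t$ of the two Riccati solutions that blow up at $t-s$ and at $t+s$. As $s\to\infty$, these converge to the extreme entire solutions.

Start from $Q_0=1$ and $T_0=1$, so that $E(Q_0)=1$ and $d_0=2$. Suppose that $Q_n$ is smooth and $T_n$-periodic, with $E_n=E(Q_n)>0$ and gap $d_n$. Take a normalized $\psi$ with $\mathcal E_{Q_n}(\psi)\le5E_n/4$. Take a smooth compactly supported cutoff $0\le b_n\le1$ that equals $1$ on the support of $\psi$, with each derivative bounded independently of $n$. Set
$$Q_{n+1}=Q_n-\frac{E_n}2\sum_{k\in\Z}b_n(\cdot-kT_{n+1}),$$
where $T_{n+1}$ is a large multiple of $T_n$. Then $E_n/2\le E_{n+1}\le3E_n/4$. In particular $\sum E_n/2\le2$, so that $|Q_n|\le1$ for all $n$.

The $H^1$ minimizer $\psi$ in \eqref{gap} for $Q_{n+1}$ satisfies $\|\psi\|_2^2\le4/E_n$. For a cutoff $\zeta$ with $\zeta(t)=1$, we have $\mathcal E_{Q_{n+1}}(\zeta\psi)=d_{n+1}(t)+\int\zeta'^2\psi^2$. Hence $d_n(t)\le d_{n+1}(t)+4/(E_nD^2)$ if $t$ is at distance at least $D$ from the new bumps. By taking $T_{n+1}$ large, we can therefore keep the mean of every $d_n$ above $1$.

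Regard $Q_n$ and $d_n$ as continuous functions on $\Sigma=\varprojlim\R/T_n\Z$. The $Q_n$ decrease to a function $Q$, uniformly together with all derivatives along the flow, and $E(Q)=0$ on every orbit. By \eqref{gap}, $d=\inf_nd_n$, so the mean of $d$ is at least $1$. The invariant set $\{d>0\}$ thus has full measure.

If both $z_\pm$ were continuous, minimality would give $\min d>0$. The function $m=(z_++z_-)/2$ solves $m'=Q-d^2/4-m^2$, which implies $E(Q)\ge\min d^2/4>0$, a contradiction. Reversing time replaces $z_\pm$ by $-z_\mp$. So we may assume that $z_-$ is discontinuous.
\end{proof}

Let $z(t;s)$ be the solution of \eqref{riccati} with $z(s;s)=-2$. For $t<s$ it lies between $-2$ and $z_-(\omega\cdot t)$. The function $\rho_s(\omega)=z(0;s)$ satisfies
$$\partial_s\rho_s=(4-Q(\omega\cdot s))D_s(\omega),\qquad D_s(\omega)=\exp\Big(2\int_0^sz(t;s)\,dt\Big),$$
and it increases to $z_-(\omega)$ as $s\to\infty$.

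\begin{lem}\label{baire}
Let $\mu>0$. For a residual set of $\omega$, there are arbitrarily large $s$ with $D_s(\omega)>\me^{-\mu^2s}$.
\end{lem}

\begin{proof}
Otherwise one of the closed sets $\{\omega:D_s(\omega)\le\me^{-\mu^2s}\hbox{ for all }s\ge k\}$ has an interior point. By minimality, every orbit enters this set within a bounded time. Since $D_s(\omega)\le\me^{2\tau}D_{s-\tau}(\omega\cdot\tau)$ for $0\le\tau\le s$, we get $D_s\le C\me^{-\mu^2s}$ on $\Sigma$. Then $\rho_s\to z_-$ uniformly, which contradicts the discontinuity of $z_-$.
\end{proof}

\subsection{Proof of Theorem \ref{thC}}

\emph{Step 1: the equation.} Let $n$ and $R$ be large numbers, to be chosen in this order. Put
$$\rho(t)=\rho_n(\omega\cdot t)=z(t;t+n),\qquad F_0(t,w)=Q(\omega\cdot t)-(\rho(t)+w)^2-\rho'(t).$$
Then $F_0(t,0)=-(4-Q(\omega\cdot(t+n)))D_n(\omega\cdot t)\le-3\me^{-4n}$. Choose $\epsilon\in(0,1/n)$ such that $F_0\le-\epsilon$ for $|w|\le\epsilon$.

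Define $F(t,w)$ for $w\in[-\epsilon,R+1]$ as follows. Let $F=F_0$ on $[0,R]$. On $[-\epsilon,0]$ and on $[R,R+1]$, interpolate by a smooth cutoff in $w$ between $F_0$ and the functions $-(w+\epsilon)$ and $R+1-w$, respectively, so that $F$ equals these functions near $-\epsilon$ and near $R+1$. For large $R$,
$$F\ge F_0,\qquad F\le-\min\{\epsilon,w+\epsilon\}\ \hbox{ on }[-\epsilon,\epsilon],\qquad F\le1\ \hbox{ on }[R,R+1].$$
The change $u=(w+\epsilon)/(R+1+\epsilon)$ turns $w_t=w_{xx}+F(t,w)$ into an equation \eqref{main} with a smooth $f$. For every $\omega$, it satisfies (A1), and (A2) with a small $\delta_0$.

Let $w$ be the solution that equals $R+1$ for $x<0$ and $-\epsilon$ for $x\geq0$ at time $0$. Let $x_v(t)$ be the position of its level $v$. The proof of \eqref{edge} applies to all levels $v\in(-\epsilon,\epsilon]$. So the lower and upper limits of $x_v(t)/t$ do not depend on $v$ in this range. By \eqref{sand}, they coincide with the two limits in Theorem \ref{thC}, for every front-like solution. It remains to find $\omega$ for which they differ.

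\medskip
\emph{Step 2: a lower bound for the upper limit.} Let $d(\omega)>0$, and put $W=(w+\rho-z_-)/d$. Since $F\ge F_0$,
$$W_t\ge W_{xx}+d\,W(1-W),\qquad W\ge-e_n/d,\qquad\hbox{where }e_n=z_--\rho_n+1/n .$$
Here $z_-$, $d$ and $e_n$ are evaluated at $\omega\cdot t$. Note that $0<e_n\le4$, and that $e_n\to0$ pointwise on $\Sigma$.

Fix a smooth positive function $h$ on $(-\infty,1)$ with $h(v)=1+v$ for $|v|\le1/4$ and $h(v)=1-v$ for $|v|\ge1/2$. For $\kappa>0$, let $\phi'=-\kappa h(\phi)$ with $\phi(0)=0$. The function $\phi(x-\xi(t))$ is a sub-solution wherever
$$\xi'\le\kappa h'(\phi)+\frac{d\,\phi(1-\phi)}{\kappa h(\phi)} .$$
To compare it with $W$, we need this only where $\phi\ge-e_n/d$. Considering separately $\phi\ge1/4$, $|\phi|\le1/4$ and $\phi<-1/4$, we see that it holds there for
$$\xi'=\kappa-C\kappa\,\one_{\{d<C\kappa^2+4e_n\}}-Ce_n/\kappa,$$
with $C$ depending only on $h$. Since $d>0$ a.e., we can fix $\kappa$ small, and then $n$ large, so that the mean of the right side over $\Sigma$ exceeds $\kappa/2$. These choices do not depend on $R$.

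We have $W(0,x)\ge1$ for $x<0$, and $\phi(+\infty)=-\infty$. Taking $\xi(0)$ very negative, we conclude that $W(t,x)\ge\phi(x-\xi(t))$. In particular $w(t,\xi(t))>0$. By Birkhoff's theorem, the $G_\delta$ set
$$\{\omega: x_0(t)>\kappa t/2\hbox{ for arbitrarily large }t\}$$
has full measure. It is therefore dense, and hence residual.

\medskip
\emph{Step 3: an upper bound for the lower limit.} Put $\mu=\kappa/7$, $\sigma=2/\mu$, and $\varphi(y)=R-1-4\tanh(ky)$. Where $\varphi\in[R,R+1]$, we have $\tanh(ky)\in[-1/2,-1/4]$. So, for a large $k\ge1$ independent of $R$, we have $\sigma\varphi'-\varphi''\ge1\ge F(t,\varphi)$ there. Where $\varphi\le R$, we have $\varphi\ge R-5$, and $\sigma\varphi'-\varphi''\ge F(t,\varphi)$ holds once $R$ is large. Fix such an $R$. Then $\min\{R+1,\varphi(x-1+\sigma t)\}$ is a super-solution lying above $w$, and so
$$w\le R\quad\hbox{for }x\ge1-\sigma t .$$

Let $s>n$ satisfy $D_s(\omega)>\me^{-\mu^2s}$. Put $\bar z=z(\cdot;s)$, $\bar w=\bar z-\rho$ and $B(t)=-2\int_0^t\bar z$. On $[0,s-n]$ we have
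$$\bar w\ge0,\qquad\bar w(s-n)=0,\qquad B(t)\ge-2t,\qquad B(s-n)\le\mu^2s+2n .$$
Consider $y=w-\bar w$ in the region $x\ge1-\sigma t$, $0\le t\le s-n$. Where $y>0$, we have $w\in[0,R]$, and therefore
$$y_t-y_{xx}=-2\bar zy-y^2\le-2\bar zy .$$
The function $R\exp(B(t)+\mu^2t-\mu(x-1))$ solves the corresponding linear equation. It is at least $R\geq y$ on the line $x=1-\sigma t$, and $y<0$ at $t=0$. So it dominates $y$ in the whole region. In particular,
$$w(s-n,3\mu s)\le R\,\me^{2n+\mu}\,\me^{-\mu^2s},$$
which is less than $\epsilon$ for large $s$. By Lemma \ref{baire}, $\liminf_{t\to+\infty} x_\epsilon(t)/t\le3\mu=3\kappa/7$ for a residual set of $\omega$.

For $\omega$ in the intersection of the two residual sets, the lower limit is at most $3\kappa/7$ and the upper limit is at least $\kappa/2$. This proves Theorem \ref{thC}. \qed

\end{document}
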